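# Knapp examples determine the decay of oscillatory integral operators in $n+1$ dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth phase on $\mathbb R^n\times\mathbb R$ and all $1\le p\le q\le\infty$, we show that the $L^p\to L^q$ norm of the oscillatory integral operator equals its best Knapp lower bound, up to a factor $\lambda^\varepsilon$. No nondegeneracy is assumed. For analytic phases the loss on $L^2$ is logarithmic, and the sharp exponents are given by a rational polygon. For every homogeneous polynomial phase in $2+1$ dimensions, we deduce that the $L^2$ exponent is given by the modified Newton distance, as conjectured by Greenleaf, Pramanik and Tang.

## 1. Introduction

Let $Q\subset\mathbb R^n$ be a closed cube and $I_0$ a compact interval. For a real phase $\Phi$ put
$$T^\Phi f(x)=\int_{I_0}e^{i\Phi(x,t)}f(t)\,dt,\qquad x\in Q .$$
We study $T_\lambda=T^{\lambda S}$ for $\lambda\ge2$, where $S$ is smooth near $Q\times I_0$. Expansion in a Fourier series shows that inserting a smooth amplitude increases the norm by at most a constant factor. If the amplitude does not vanish, the two norms are comparable.

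**Previous results.** For $n=1$, Phong and Stein [PS] found the sharp $L^2$ decay for all analytic phases. Rychkov [R] and Greenblatt [G] treated smooth phases, and Xiao [Xi] found the sharp $L^p$ bounds for analytic phases. For nondegenerate phases in higher dimensions, see Hörmander [H] and Bak–Lee [BL].

For degenerate phases with $n\ge2$, sharp results were known only for special classes. In $2+1$ dimensions these include:

- homogeneous polynomials whose two extreme coefficients in $t$ have no repeated factors (Tang [T], Lang–Tang [LT]);
- certain sums of two monomials (Xu [X1, X2], Cho–Lee–Yang [CLY]);
- the phases $P(x)t^k$ (Xu [X3]).

Greenleaf, Pramanik and Tang [GPT] treated generic homogeneous phases in higher dimensions. They conjectured that a modified Newton distance gives the $L^2$ exponent of a homogeneous phase. Lang and Tang verified this for their class.

**New results.** For $\xi\in Q$ and an interval $J\subset I_0$, define
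$$E(\xi,J)=\{x\in Q:\ \operatorname{osc}_J\big(\Phi(x,\cdot)-\Phi(\xi,\cdot)\big)\le1\},$$
where $\operatorname{osc}=\sup-\inf$. Define the *Knapp constant*
$$\mathcal K_{p,q}(\Phi)=\sup_{\xi,J}\,|E(\xi,J)|^{1/q}\,|J|^{1/p'} .$$
If $f=e^{-i\Phi(\xi,\cdot)}\mathbf 1_J$, then $|T^\Phi f|\ge|J|/2$ on $E(\xi,J)$. Hence $\|T^\Phi\|_{p\to q}\ge\frac12\mathcal K_{p,q}(\Phi)$. Our main theorem is the converse.

**Theorem 1.** *Let $n\ge1$, let $S$ be any real $C^\infty$ phase, and let $1\le p\le q\le\infty$. For every $\varepsilon>0$,*
$$\tfrac12\,\mathcal K_{p,q}(\lambda S)\le\|T_\lambda\|_{p\to q}\le C_\varepsilon\lambda^\varepsilon\,\mathcal K_{p,q}(\lambda S).$$

**Theorem 2.** *If $S$ is real-analytic, then*
$$\|T_\lambda\|_{2\to2}\le C(\log\lambda)^{3n+1/2}\,\mathcal K_{2,2}(\lambda S).$$

In both theorems the constants are uniform over polynomials of bounded degree with $\sup|S|\le1$.

**Theorem 3.** *If $S$ is real-analytic, there are finitely many pairs $(a_i,b_i)$ of nonnegative rationals such that, for all $1\le p\le q\le\infty$,*
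$$c\lambda^{-\sigma}\le\|T_\lambda\|_{p\to q}\le C_\varepsilon\lambda^{-\sigma+\varepsilon},\qquad \sigma=\min_i\Big(\frac{a_i}q+\frac{b_i}{p'}\Big).$$
*For $p=q=2$, the factor $\lambda^\varepsilon$ can be replaced by $(\log\lambda)^{7n/2}$.*

*The same pairs serve for all sufficiently small cubes centred at a given point. They therefore serve for all smooth amplitudes supported near that point and nonzero there.*

Now let $n=2$, and let $S$ be a homogeneous polynomial of degree $m$. Terms depending only on $x$ or only on $t$ do not affect the norm, so write
$$S=\sum_{j=1}^{m-1}h_j(x)t^j\not\equiv0 .$$
The Newton distance of $S$ is the least $d$ for which some convex combination of the exponent vectors of $S$ is at most $(d,d,d)$ in each coordinate. The *modified Newton distance* $\delta$ is the largest Newton distance of $S(Ax,t)$ over $A\in GL_2(\mathbb R)$.

**Theorem 4.** *For every such $S$, on $[-1,1]^3$,*
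$$c\lambda^{-1/(2\delta)}\le\|T_\lambda\|_{2\to2}\le C\lambda^{-1/(2\delta)}(\log\lambda)^{8}.$$

These theorems determine the sharp power of $\lambda$. We do not determine the exact power of $\log\lambda$, which several of the cited papers do for their classes. Section 8 shows that some logarithm is necessary in Theorem 2, that Theorem 1 fails in $2+2$ dimensions, and that Theorem 4 fails in $3+1$ dimensions.

**Methods.** Theorem 1 uses the broad–narrow argument of Bourgain and Guth [BG]. This argument was combined with multilinear $L^2$ estimates for curves by Ham and Lee [HL], and applied to a degenerate phase in [X1]. Theorem 2 uses the stationary set method of Basu, Guo, Zhang and Zorin-Kranich [BGZZ]. Its combination with $T^*T$ and Schur's test also appears in [HWZ]. The main new ingredients are the slicing lemma of Section 3 and the decomposition of Section 5.

## 2. Tame sets

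We use globally subanalytic sets and functions. They include semialgebraic sets and analytic functions restricted to compact cubes. They form an o-minimal structure, so they are closed under first-order definitions [vdD].

Call a set or function *tame* if it belongs to a globally subanalytic family, with finitely many real parameters, that is fixed in advance. Implicit constants may depend on the family but never on the parameters. For example, polynomials of bounded degree are tame, and so is $\lambda S$ for a fixed analytic $S$. A fixed first-order construction applied to tame objects gives tame objects.

We use four known facts.

**(T1) Cell decomposition** [vdD]. A tame set is a disjoint union of $O(1)$ tame $C^1$ cells. A bounded open cell has the form $\{(x',u):x'\in U',\ a(x')<u<b(x')\}$, and cells that are not open are null. After removing $O(1)$ points, the domain of a tame function of one variable consists of $O(1)$ intervals on which the function is $C^2$ and monotone.

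**(T2) Quasi-convex decomposition with parameters** [KP]. There is $M$, depending only on $D$, with the following property. Every tame subset of $\mathbb R^D$ is a union of $O(1)$ tame pieces, and any two points $y,y'$ of a piece are joined within it by a path of length at most $M|y-y'|$.

**(T3) Preparation** [LR]. The domain of a tame function $g$ of one variable splits into $O(1)$ points and intervals, and on each interval $|g(r)|\approx c|r-\theta|^\alpha$ with $c\ge0$. The exponent $\alpha$ lies in a fixed finite set of rationals. The endpoints and $c,\theta,\alpha$ are globally subanalytic functions of the parameters.

**(T4) Volumes** [CLR, DMM]. The volume of a bounded tame set, as a function of the parameters, is definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$. In particular, it has $O(1)$ intervals of monotonicity in any one parameter.

**Lemma 5.** *Fix $\eta>0$. A tame set $Y\subset\mathbb R^D$ of dimension at most $k\le D$ is a union of $O_\eta(1)$ tame pieces with the following property. For each piece there is a $k$-dimensional subspace $V$ such that*
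$$\operatorname{dist}(y-y',V)\le\eta|y-y'|\quad\text{for all }y,y'\text{ in the piece.}\tag{2.1}$$

*Proof.* Split $Y$ into $C^1$ cells. Using a finite net in the Grassmannian, split each cell into tame sets on which all unit tangent vectors of the cell lie within $\eta/M$ of a fixed $V$. Apply (T2) to these sets. Integrating the $V^\perp$ component of the velocity along the resulting paths gives (2.1). ∎

When $\eta=1/2$, orthogonal projection onto $V$ is bi-Lipschitz on each piece, with constant $2$. Consequently
$$\mathcal H^k(Y\cap B(y,s))\lesssim s^k\qquad(Y\text{ tame},\ \dim Y\le k).\tag{2.2}$$

## 3. A slicing lemma

Suppose that a set meets tame sets of every dimension in no more measure than a ball of radius $\rho$ can. The next lemma shows that it then meets each *individual* tame set in little more measure than the best such ball does. The set itself need not be tame.

**Lemma 6.** *Let $X\subset\mathbb R^D$ be Borel and let $\rho>0$. Suppose that*
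$$\mathcal H^k(X\cap Y)\lesssim\rho^k\tag{3.1}$$
*for every $k\ge0$ and every tame $Y$ with $\dim Y\le k$. Let $0<\varepsilon<1$. Then every bounded tame $W$ with $\dim W\le k$ satisfies*
$$\mathcal H^k(X\cap W)\lesssim m_k(W)^{1-\varepsilon}\rho^{k\varepsilon},\qquad m_k(W):=\sup_y\mathcal H^k(W\cap B(y,\rho)).$$
*The constant depends only on $\varepsilon$, on the family of $W$, and on the constants in (3.1) for finitely many families determined by it.*

*Proof.* We induct on $k$. If $k=0$, then $W$ has $O(1)$ points, and $m_0(W)\ge1$ unless $W$ is empty.

Let $k\ge1$ and write $m=m_k(W)$. By Lemma 5 we may assume that the orthogonal projection $\pi$ onto some $k$-plane is bi-Lipschitz on $W$, with constant $2$. Let $O$ be the interior of $\pi(W)$ in that plane. The set $\pi(W)\setminus O$ is null. For $y\in O$ put $\Delta(y)=\operatorname{dist}(y,\partial O)$.

If $\Delta\ge\rho$ somewhere, then $m\gtrsim\rho^k$, and (3.1) gives the claim.

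Otherwise, for $0<s<\rho$ let $W_s=W\cap\pi^{-1}\{\Delta=s\}$. These sets are tame. They have dimension at most $k-1$, since level sets of $\Delta$ have empty interior. We claim that
$$m_{k-1}(W_s)\lesssim m/s.\tag{3.2}$$

Let $B$ be a ball of radius $\rho$. Choose a maximal $s$-separated subset of $\pi(W_s\cap B)$, and let $\nu$ be its cardinality. The open balls of radius $s/2$ about its points are disjoint and lie in $O$. Their preimages in $W$ lie in $2B$, so $\nu s^k\lesssim m$. On the other hand, $W_s\cap B$ is covered by $\nu$ balls of radius $2s$. By (2.2), $\mathcal H^{k-1}(W_s\cap B)\lesssim\nu s^{k-1}$. This proves (3.2).

Since $|\nabla\Delta|=1$ almost everywhere in $O$, the coarea formula and the induction hypothesis give
$$\mathcal H^k(X\cap W)\lesssim\int_0^\rho\mathcal H^{k-1}(X\cap W_s)\,ds\lesssim\int_0^\rho\Big(\frac ms\Big)^{1-\varepsilon}\rho^{(k-1)\varepsilon}\,ds=\frac{m^{1-\varepsilon}\rho^{k\varepsilon}}{\varepsilon}.\qquad∎$$

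## 4. Proof of Theorem 1

The operator norm and $\mathcal K_{p,q}$ scale in the same way under translations and dilations of $x$ and of $t$. Neither increases on passing to a smaller box. We take $Q=[0,1]^n$ and $I_0=[0,1]$.

If $p=1$ or $q=\infty$, then $\|T_\lambda\|_{p\to q}\le1=\mathcal K_{p,q}$. So assume $1<p\le q<\infty$. We first treat polynomials.

**Proposition 7.** *Let $\Phi$ be a polynomial of degree at most $d$ with $\sup_{Q\times I_0}|\Phi|\le\Lambda$, where $\Lambda\ge2$. Then*
$$\|T^\Phi\|_{p\to q}\le C(n,d,p,q,\varepsilon)\,\Lambda^\varepsilon\,\mathcal K_{p,q}(\Phi).$$

Write $\mathcal K=\mathcal K_{p,q}(\Phi)$ and $T_Jf=T^\Phi(f\mathbf 1_J)$. Define $F:Q\to\mathbb R^d$ by
$$\partial_t\Phi(x,t)=F(x)\cdot\gamma(t),\qquad\gamma(t)=(1,t,\dots,t^{d-1}).$$
Then $|F|+|DF|\lesssim\Lambda$. Since $E(\xi,J)=Q$ when $|J|=c/\Lambda$, we have
$$\mathcal K\gtrsim\Lambda^{-1/p'}.\tag{4.1}$$

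Fix an integer $N\ge2d$, on which constants may depend. Given an interval $I$, divide it into $N$ equal subintervals $J$. Let $B_If(x)$ be the $2d$-th largest of the numbers $|T_Jf(x)|$. Then
$$|T_If|\le2d\max_J|T_Jf|+N\,B_If.\tag{4.2}$$

In Steps 1–3 we assume $\|f\|_p=1$ and $0<\alpha\le1$, and we put
$$s=\min(p,2),\qquad\rho=\alpha^{-s'}\ge1,\qquad X=\{x\in Q:B_{I_0}f(x)>\alpha\}.$$
Note that $\|f\|_s\le1$.

### Step 1. A counting estimate

*If $Y\subset\mathbb R^d$ is tame and $\dim Y\le k$, then every $1$-separated subset of $F(X)\cap Y$ has $O(\rho^k)$ points.*

The case $k=0$ is trivial, and we may assume $1\le k\le d$.

If $\tau_1,\dots,\tau_d\in[0,1]$ are $1/N$-separated, the Vandermonde formula gives $\max_i|v\cdot\gamma(\tau_i)|\gtrsim|v|$ on $\mathbb R^d$. By the Cauchy–Binet formula, for each $k$-dimensional subspace $V$ we can select $k$ of these points such that, after relabelling,
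$$\max_{i\le k}|v\cdot\gamma(\tau_i)|\ge c_N|v|\qquad(v\in V).$$
Here $c_N>0$ depends only on $N$ and $d$. Fix $\eta=\eta(N,d)$, with $1/\eta$ an integer, so small that this implies
$$\max_{i\le k}|v\cdot\gamma(t_i)|\ge\tfrac12c_N|v|\quad\text{if }\operatorname{dist}(v,V)\le\eta|v|\text{ and }|t_i-\tau_i|\le\eta.\tag{4.3}$$
By Lemma 5 we may assume that $Y$ satisfies (2.1) for a single $V$.

Let $x_\nu\in X$ be points whose images $F(x_\nu)$ lie in $Y$ and are $1$-separated. For each $\nu$ there are $d$ pairwise non-adjacent intervals $J$ of length $1/N$ with $|T_Jf(x_\nu)|>\alpha$. Divide each of them into $1/\eta$ equal parts. One part $\omega$ satisfies $|T_\omega f(x_\nu)|>\eta\alpha$. The centres of these $d$ parts are $1/N$-separated, so we can select $k$ parts $\omega_1,\dots,\omega_k$ whose centres $\tau_i$ satisfy (4.3). There are $O(1)$ possible selections, so we may assume that the selection is the same for every $\nu$.

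For $\mathbf t\in\mathbb R^k$ put $\Psi_\nu(\mathbf t)=\sum_{i\le k}\Phi(x_\nu,t_i)$. Let $\chi$ be a real smooth cutoff that equals $1$ on $\prod\omega_i$ and is supported where $|t_i-\tau_i|\le\eta$ for all $i$.

Let $v=F(x_\nu)-F(x_{\nu'})$. On the support of $\chi$, (4.3) gives $|\nabla(\Psi_\nu-\Psi_{\nu'})|\gtrsim|v|$. All derivatives of $\Psi_\nu-\Psi_{\nu'}$ of positive order are $O(|v|)$. Integration by parts yields
$$\Big|\int e^{i(\Psi_\nu-\Psi_{\nu'})}\chi^2\,d\mathbf t\Big|\lesssim(1+|v|)^{-d-1}.$$

By separation and Schur's test, the map $g\mapsto\big(\int e^{i\Psi_\nu}\chi g\big)_\nu$ is bounded from $L^2$ to $\ell^2$. It is also bounded from $L^1$ to $\ell^\infty$, and hence from $L^s$ to $\ell^{s'}$. Taking $g=\bigotimes_i f\mathbf 1_{\omega_i}$, we get
$$\#\{\nu\}\,(\eta\alpha)^{ks'}\le\sum_\nu\prod_{i\le k}|T_{\omega_i}f(x_\nu)|^{s'}\lesssim1 .$$
This proves the claim.

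### Step 2. Comparison with one ball

Let $\mu(\rho)=\sup_y|\{x\in Q:|F(x)-y|\le\rho\}|$. We claim that
$$|X|\lesssim\Lambda^{n\varepsilon}\mu(\rho).\tag{4.4}$$

Put $\Gamma(x)=(x,F(x))$. Let $Y\subset\mathbb R^{n+d}$ be tame with $\dim Y\le k$, and apply Step 1 to its projection to $\mathbb R^d$. Since $Q$ is bounded, $\Gamma(X)\cap Y$ is covered by $O(\rho^k)$ balls of radius $O(1)$. By (2.2), the set $\Gamma(X)$ satisfies (3.1).

For $j\ge0$, let $Q_j$ be the set where the Jacobian $\det(I+DF^{\mathsf T}DF)^{1/2}$ lies in $[2^j,2^{j+1})$. The sets $W_j=\Gamma(Q_j)$ belong to one tame family, and $m_n(W_j)\le2^{j+1}\mu(\rho)$. The area formula and Lemma 6 give
$$|X|\le\sum_j2^{-j}\mathcal H^n(\Gamma(X)\cap W_j)\lesssim\sum_j2^{-j\varepsilon}\mu(\rho)^{1-\varepsilon}\rho^{n\varepsilon}.$$
If $\rho\le\Lambda$, then $\mu(\rho)\gtrsim(\rho/\Lambda)^n$, and (4.4) follows. If $\rho>\Lambda$, then $\mu(\rho)\gtrsim1$, and (4.4) is trivial.

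### Step 3. Comparison with Knapp examples

We claim that
$$\mu(\rho)\lesssim\mathcal K^q\rho^{q/s'}=\mathcal K^q\alpha^{-q}.\tag{4.5}$$
Let $Z=\{x\in Q:|F(x)-y|\le\rho\}$. For $x,\xi\in Z$ and $r\le1$,
$$\operatorname{osc}_{[0,r]}\big(\Phi(x,\cdot)-\Phi(\xi,\cdot)\big)\le|F_1(x)-F_1(\xi)|\,r+C\rho r^2 .$$

If $p\le2$, take $r=c/\rho$. Then $Z\subset E(\xi,[0,r])$, so $|Z|\lesssim\mathcal K^q\rho^{q/p'}$.

If $p>2$, take $r=c\rho^{-1/2}$. Split $Z$ into $O(\rho^{1/2})$ sets on each of which $F_1$ varies by at most $\rho^{1/2}$. Each of them lies in some $E(\xi,[0,r])$. Therefore
$$|Z|\lesssim\mathcal K^q\rho^{(1+q/p')/2}\le\mathcal K^q\rho^{q/2},$$
where the last inequality uses $p\le q$. This proves (4.5).

### Step 4. Iteration

We have $B_{I_0}f\le1$. Integrate (4.4) and (4.5) over $1/\Lambda\le\alpha\le1$, and use (4.1) for smaller $\alpha$. After renaming $\varepsilon$, this gives $\|B_{I_0}f\|_q\lesssim\Lambda^\varepsilon\mathcal K\|f\|_p$.

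The hypotheses on $\Phi$ are preserved when a subinterval $I$ is rescaled to $[0,1]$. Hence
$$\|B_If\|_q\lesssim\Lambda^\varepsilon\mathcal K\|f\|_{L^p(I)}\qquad(I\subset I_0).$$
Let $\mathcal D_j$ be the partition of $I_0$ into intervals of length $N^{-j}$. Since $p\le q$,
$$\Big\|\max_{I\in\mathcal D_j}B_If\Big\|_q\le\Big(\sum_{I\in\mathcal D_j}\|B_If\|_q^q\Big)^{1/q}\lesssim\Lambda^\varepsilon\mathcal K\|f\|_p .$$

Iterating (4.2) $l=\lceil\log_N\Lambda\rceil$ times gives
$$|T^\Phi f|\le(2d)^l\Big(\max_{I\in\mathcal D_l}|T_If|+N\sum_{j<l}\max_{I\in\mathcal D_j}B_If\Big).$$
By Hölder's inequality and (4.1), the first maximum is at most $\Lambda^{-1/p'}\|f\|_p\lesssim\mathcal K\|f\|_p$. Choose $N$ so large that $\log_N(2d)\le\varepsilon$. Then $\|T^\Phi\|_{p\to q}\lesssim\Lambda^{3\varepsilon}\mathcal K$, which proves Proposition 7.

### Step 5. Smooth phases

Since $\mathcal K_{p,q}(\lambda S)\gtrsim1/\lambda$, we may assume that $\lambda$ is large. Fix $d$, and divide $[0,1]^{n+1}$ into cubes of side $1/M$, where $M=\lceil\lambda^{1/d}\rceil$.

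Rescale one such cube to unit size. Taylor's theorem writes the phase there as $\Phi+R$, where $\deg\Phi\le d$ and $|\Phi|\lesssim\lambda$. The function $R$ and each of its derivatives are $O(\lambda M^{-d-1})=O(1/M)$.

Treating $e^{iR}$ as an amplitude, Proposition 7 gives
$$\|T^{\Phi+R}\|_{p\to q}\lesssim\lambda^\varepsilon\mathcal K_{p,q}(\Phi).$$
By Markov's inequality, a polynomial of degree at most $d$ with oscillation at most $1$ on $J$ has oscillation at most $1/2$ on every subinterval of length $c_d|J|$. Since $4\sup|R|\le1/2$, it follows that $\mathcal K_{p,q}(\Phi)\lesssim\mathcal K_{p,q}(\Phi+R)$.

Scaling back and summing over the cubes gives
$$\|T_\lambda\|_{p\to q}\lesssim\lambda^{\varepsilon+(n+1)/d}\,\mathcal K_{p,q}(\lambda S).$$
Since $d$ is arbitrary, Theorem 1 follows. ∎

## 5. Proof of Theorem 2

Let $h(x,t)$ be tame and continuous in $t$. Write $h_J(x)$ for its average over $t\in J$. Call a product $V\times I$ *regular* if $V$ is tame and there is a number $A\ge1$ such that
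$$|h(x,t)-h(\tilde x,t)|\lesssim A\qquad(x,\tilde x\in V,\ t\in I),\tag{5.1}$$
$$|\{x\in V:|h_J(x)-c|\le\tau\}|\lesssim|V|\,\tau/A\qquad(J\subset I\text{ an interval},\ c\in\mathbb R,\ \tau\ge1).\tag{5.2}$$
A *layer* is a finite union of regular products $V_i\times I_i$ in which the intervals $I_i$ are disjoint and the sets $V_i$ have bounded overlap.

**Lemma 8.** *Let $U\subset[0,1]^n$ be tame and let $I_*\subset[0,1]$ be a dyadic interval. Suppose $|h|\le\Lambda$ on $U\times I_*$, where $\Lambda\ge2$, and put $L=\log\Lambda$. Then $U\times I_*$ can be partitioned into $O(L^{3n})$ layers and a set of measure $O(L^{3n}\Lambda^{-2}|I_*|)$. All the products have $A\le\Lambda^3$.*

*Proof.* We induct on $n$. For $n=0$, the set $U$ is empty or a point of mass one, and we take $A=1$. For $n\ge1$ write $x=(x',u)$. We make three subdivisions, each into $O(L)$ classes.

*(a) Size of the derivative.* By (T1), $\int|\partial_uh|\,du\lesssim\Lambda$ for fixed $(x',t)$. So we may discard the set where $\partial_uh$ does not exist or $|\partial_uh|>\Lambda^3$. Split the rest into $O(L)$ tame sets $\Omega$. On one of them $|\partial_uh|<1$. On each of the others, $\partial_uh$ has a fixed sign and $2^k\le|\partial_uh|<2^{k+1}$ for a fixed $k\ge0$.

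*(b) Length in $t$.* Fix $\Omega$. For a dyadic interval $I\subset I_*$, let $U_I$ be the set of $x$ for which $I$ is a maximal dyadic interval contained in the section $\Omega_x$. This set is tame.

Each section $\Omega_x$ has $O(1)$ components. Hence the sets $U_I$ with $|I|$ fixed have bounded overlap. For the same reason, the products $U_I\times I$ with $|I|\ge\Lambda^{-2}|I_*|$ partition $\Omega$ up to measure $O(\Lambda^{-2}|I_*|)$. Group these products by $|I|$.

*(c) Length in $u$.* Split each $U_I$ into $O(1)$ cells and discard the null ones. Split each open cell $\{a(x')<u<b(x')\}$ according to the dyadic number $\ell$ with $\ell\le b-a<2\ell$. Discard the parts with $\ell<\Lambda^{-2}$. For each group in (b), this removes measure $O(\Lambda^{-2}|I_*|)$.

We now have $O(L^3)$ collections of products
$$\{x'\in U',\ a(x')<u<b(x')\}\times I.$$
In each collection the intervals are disjoint and the spatial sets have bounded overlap.

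For each product, apply the induction hypothesis on $U'\times I$ to
$$h'(x',t)=h\big(x',\tfrac12(a(x')+b(x')),t\big).$$
Lift the resulting partition by restoring the fibres $a<u<b$. Number the layers obtained from each product, and within each collection unite the layers with the same number. This preserves disjointness of the intervals and bounded overlap. The number of unions and the total discarded measure obey the stated bounds.

It remains to show that the lift $V\times I'$ of a regular product $V'\times I'$, with parameter $A'$, is regular. We have $|V|\approx\ell|V'|$. Put $A_1=2^k\ell$, or $A_1=1$ in the class where $|\partial_uh|<1$. Put $A=\max(A',A_1)$.

On $V\times I'$ we have $|h-h'|\le2A_1$, which gives (5.1). It also shows that the set in (5.2) projects into $\{x'\in V':|h'_J-c|\le\tau+2A_1\}$. This last set has measure
$$\lesssim|V'|\min\big(1,(\tau+A_1)/A'\big).$$
Each fibre of the set in (5.2) has measure
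$$\lesssim\ell\min(1,\tau/A_1)\approx\ell\tau/(\tau+A_1).$$
Indeed, in the class with index $k$ we have $|h_J(x',u)-h_J(x',\tilde u)|\ge2^k|u-\tilde u|$. In the remaining class the bound is trivial, since $\tau\ge1=A_1$. The product of the two bounds is $O(|V|\tau/A)$, which is (5.2). ∎

We also need the stationary set estimate of [BGZZ]. For a bounded tame function $\phi$ on a bounded tame set $V$,
$$\Big|\int_Ve^{i\phi}\,dx\Big|\lesssim\sup_cv(c),\qquad v(c)=|\{x\in V:|\phi(x)-c|\le1\}|.\tag{5.3}$$
We recall their proof. Fubini's theorem gives $\int e^{ic}v(c)\,dc=2\sin(1)\int_Ve^{i\phi}\,dx$. By (T4), the total variation of $v$ is $O(\sup v)$. Integration by parts gives (5.3).

Now let $\Phi=\lambda S$ and $\mathcal K=\mathcal K_{2,2}(\Phi)$. Apply Lemma 8 on $[0,1]^{n+1}$ with $h=\partial_t\Phi$ and $\Lambda=C\lambda$.

Let $T_0$ be the operator whose kernel is restricted to one regular product $V\times I$. Up to conjugation, the kernel of $T_0^*T_0$ at $s<t$ is $\int_V\exp\big(i(t-s)h_{[s,t]}(x)\big)dx$. By (5.3), and by (5.2) with $\tau=1/(t-s)$, its modulus is
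$$\lesssim|V|\min\Big(1,\frac1{A|t-s|}\Big).$$
Schur's test gives $\|T_0\|^2\lesssim L\,|V|\min(|I|,1/A)$.

By (5.1), $V\subset E(\xi,J)$ for any $\xi\in V$ and any $J\subset I$ of length $c\min(|I|,1/A)$. Hence $\|T_0\|\lesssim L^{1/2}\mathcal K$.

The same bound holds for a whole layer, by disjointness of the intervals and bounded overlap. The discarded set contributes Hilbert–Schmidt norm $O(L^{3n/2}\Lambda^{-1})$, which is acceptable because $\mathcal K\gtrsim\Lambda^{-1/2}$. Summing over the $O(L^{3n})$ layers proves Theorem 2. ∎

## 6. Proof of Theorem 3

We replace volume by a subanalytic quantity. For $E\subset[0,1]$, let $\nu(E)$ be the supremum of the lengths of intervals in $E$. For $E\subset[0,1]^n$, put $\nu(E)=\sup_{\ell>0}\ell\,\nu(E_\ell)$. Here $E_\ell$ is the set of $x'\in[0,1]^{n-1}$ whose fibre in $E$ contains an interval of length $\ell$. This is a first-order definition.

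For tame $E$, Fubini's theorem gives $\nu(E)\le|E|$. Conversely,
$$\nu(E)\le v\le1\quad\Longrightarrow\quad|E|\lesssim v\log^{n-1}(2/v).$$
This follows by induction from $|E|\lesssim\int_0^1|E_\ell|\,d\ell$ and $\nu(E_\ell)\le\min(1,v/\ell)$.

Let $V(\lambda,r)$ be the supremum of $\nu(E(\xi,J))$ for the phase $\lambda S$, over $\xi\in Q$ and $|J|=r$. This function is globally subanalytic and nonincreasing in $r$. It satisfies $\lambda^{-n}\lesssim V\le1$, and $V=1$ for $r\le c_0/\lambda$. Therefore
$$\mathcal K_*:=\sup_{c_0/\lambda\le r\le1}V(\lambda,r)^{1/q}r^{1/p'}$$
satisfies
$$\mathcal K_*\le\mathcal K_{p,q}(\lambda S)\lesssim(\log\lambda)^{(n-1)/q}\,\mathcal K_*.\tag{6.1}$$

Apply (T3) to $V$ as a function of $r$. From $[cc_0/\lambda,1]$ remove the break points, and remove the interval $[|\theta|/2,2|\theta|]$ for each centre $\theta$. Call the remaining set $\mathcal R$. If $c$ is small, $\mathcal R$ meets $[cr,r]$ for every $r\in[c_0/\lambda,1]$. Since $V$ is monotone, $\mathcal K_*$ is comparable to the same supremum taken over $\mathcal R$.

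On each of the $O(1)$ components of $\mathcal R$, the function $V$ is comparable to a monomial $c(\lambda)r^\alpha$. The supremum of a monomial on an interval is its value at an endpoint. Thus
$$\mathcal K_*\approx\max_i v_i(\lambda)^{1/q}\,r_i(\lambda)^{1/p'},$$
where the $v_i$ and $r_i$ are positive, bounded, globally subanalytic, and independent of $p$ and $q$. By (T3), for large $\lambda$ we have $v_i\approx\lambda^{-a_i}$ and $r_i\approx\lambda^{-b_i}$ with nonnegative rational exponents. The estimates of Theorem 3 now follow from (6.1) and Theorems 1 and 2.

For the last assertion, carry the side length of the cube as an extra parameter. By (T3), the exponents are subanalytic functions of this parameter with finitely many values. They are therefore constant for all sufficiently small side lengths. ∎

## 7. Proof of Theorem 4

Note that $\delta\ge\max(1,m/3)$. In particular,
$$(m-1)/2\le2\delta-1.\tag{7.1}$$

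For the lower bound, use linear coordinates in which the Newton distance is $\delta$. A supporting plane of the Newton polyhedron at $(\delta,\delta,\delta)$ gives weights $\beta_i\ge0$ with $\sum\beta_i=1/\delta$ and $\beta\cdot\alpha\ge1$ for every exponent $\alpha$ of $S$. On the centred box with sides $c\lambda^{-\beta_i}$ we have $|\lambda S|\le1/4$. Thus $\mathcal K_{2,2}(\lambda S)^2\gtrsim\lambda^{-1/\delta}$.

By Theorem 2, the upper bound follows once we prove
$$|E(\xi,J)|\,|J|\lesssim\lambda^{-1/\delta}\log^2\lambda.\tag{7.2}$$
We need two lemmas. We repeatedly use the fact that the supremum of a polynomial of bounded degree grows by a bounded factor when an interval or parallelogram is enlarged by a bounded factor.

**Lemma 9.** *Let $Z\subset\mathbb R^2$ be convex, symmetric about $0$, and of diameter $O(1)$. For $0<\tau\lesssim1$ and every $c\in\mathbb R$,*
$$\sup_{Z\times[-\tau,\tau]}|t\partial_tS-ct^m|\gtrsim(|Z|\tau)^\delta .$$

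*Proof.* Taking coefficients in $t$, the left side is $\gtrsim\max_j\tau^j\sup_Z|h_j|$.

Cover the unit circle by finitely many open arcs with the following property. After a rotation taking the centre of the arc to $(1,0)$, every nonzero $h_j$ satisfies $|h_j(\cos\vartheta,\sin\vartheta)|\approx|\vartheta|^{\nu_j}$ on the arc, where $\nu_j$ is its order of vanishing at the centre.

The set $Z$ contains a centred ellipse of comparable area. It therefore contains a sector with vertex $0$, radius $a$ and angle $\theta\le1$, with $a^2\theta\gtrsim|Z|$. Shrinking $\theta$ by a constant factor, we may assume that the sector lies over one of the arcs.

Then $\sup_Z|h_j|\gtrsim a^{m-j}\theta^{\nu_j}$. In the rotated coordinates, every monomial $x^\alpha$ of $h_j$ has $\alpha_2\ge\nu_j$. So the left side is $\gtrsim a^{\alpha_1}(a\theta)^{\alpha_2}\tau^j$ for every exponent $(\alpha_1,\alpha_2,j)$ of $S$ in these coordinates. Some convex combination of these exponents is at most $(\delta,\delta,\delta)$. The corresponding geometric mean proves the lemma. ∎

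The second lemma replaces a curved strip by a straight one.

**Lemma 10.** *Let $g(w,z)$ be a polynomial of degree at most $D$. Let $\phi$ be tame on $[0,1]$ with $|\phi|\le1$, and let $0<s\le1$. Suppose $|g|\le M$ whenever $0\le w\le1$ and $|z-\phi(w)|\le s$. Then there are $a,b=O(1)$ and $s\le\kappa\lesssim1$ such that all coefficients of $g(w,a+bw+\kappa z)$ are $O\big((\kappa/s)^{D/2}M\big)$.*

*Proof.* By (T1) and (T3), there is an interval $I$ of length $\gtrsim1$ on which $\phi$ is $C^2$ and $|\phi''|\approx\beta$ for some constant $\beta\ge0$. Since $\phi$ is bounded, $\beta\lesssim1$. Let $a+bw$ be the chord of $\phi$ over $I$. Then $a,b=O(1)$, and $|\phi-a-bw|\lesssim\beta$ on $I$.

If $\beta\le s$, take $\kappa=s$. Then $|g|\lesssim M$ for $w\in I$ and $|z-a-bw|\le s$, which gives the claim.

Otherwise take $\kappa=\beta$. Put $\tilde g(w,z)=g(w,a+bw+\kappa z)$ and $\psi=(\phi-a-bw)/\kappa$. On $I$, the function $\psi$ is bounded in $C^2$ and $|\psi''|\approx1$. Markov's inequality gives $|\partial_z^i\tilde g(w,\psi(w))|\lesssim(\kappa/s)^iM$. It therefore suffices to prove that the coefficient norm of $\tilde g$ satisfies
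$$\|\tilde g\|\lesssim\max_{0\le i\le D/2}\ \sup_{w\in I}|\partial_z^i\tilde g(w,\psi(w))| .$$

Suppose that no uniform constant works. By compactness we obtain a nonzero polynomial $g_\infty$ of degree at most $D$, and a strictly convex or strictly concave function $\psi_\infty$ on an interval, such that $g_\infty(w,\cdot)$ vanishes to order greater than $D/2$ at $\psi_\infty(w)$ for every $w$.

For all but finitely many $w$, the square-free part of $g_\infty$ has only simple roots in $z$. For these $w$, the point $(w,\psi_\infty(w))$ is a zero of an irreducible factor of multiplicity greater than $D/2$. Such a factor is linear. A line meets the graph of $\psi_\infty$ in at most two points, so we have a contradiction. ∎

*Proof of (7.2).* Let $E=E(\xi,J)$. Since $\delta\ge1$, we may assume $|E|\ge1/\lambda$. Reflections, and the interchange of $x_1$ and $x_2$, preserve $\delta$. So after passing to subsets of comparable measure we may assume
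$$E\subset\{|x_2|\le x_1\},\qquad J=[t_0,(1+r)t_0],\qquad t_0>0,\quad 0<r\le1 .$$

Write $x=(u,u\omega)$. Pigeonhole dyadically in $u$, and then in the length of the longest $u$-interval in the fibre over $\omega$. Since $|E|\gtrsim1/\lambda$, only $O(\log\lambda)$ values matter at each step. By (T1) we obtain $R,\ell\le1$, an interval $[\omega_0,\omega_0+\theta]\subset[-1,1]$, and a tame function $u(\omega)\in[R,2R]$ on this interval, such that
$$(u,u\omega)\in E\ \text{ for }u(\omega)\le u\le(1+\ell)u(\omega),\qquad|E|\lesssim R^2\ell\theta\log^2\lambda.\tag{7.3}$$

Markov's inequality in $t$ gives
$$|\partial_tS(x,t)-\partial_tS(\xi,t)|\lesssim(\lambda rt_0)^{-1}\qquad\text{on }E\times J.\tag{7.4}$$
Put $G=\partial_tS-ct^{m-1}$, with $c$ chosen so that $G(\xi,t_0)=0$. This polynomial is homogeneous of degree $m-1$. Set
$$s=\max(\ell,r),\qquad M=\frac{s}{\lambda\ell rt_0}.$$
We claim that $|G(u,u\omega,t_0)|\lesssim M$ on a $u$-interval of length $\approx sR$ with endpoint $u(\omega)$.

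If $\ell\ge r$, this follows from (7.3) and (7.4). Suppose $r>\ell$. Markov's inequality in $u$, applied to (7.4), gives
$$|x\cdot\nabla_xG|\lesssim(\lambda\ell rt_0)^{-1}\qquad\text{for }u=u(\omega),\ t\in J.$$
By homogeneity, the same bound holds for $t=t_0$ and $u(\omega)/(1+r)\le u\le u(\omega)$. Integrating in $u$ from $u(\omega)$, and using (7.4) there, proves the claim.

Now define
$$\tilde G(y_1,y_2,z)=G\big(Ry_1,\ R(\omega_0y_1+\theta y_2),\ t_0z\big),\qquad g(w,z)=\tilde G(1,w,z).$$
For $\omega=\omega_0+\theta w$ we have $G(u,u\omega,t_0)=(u/R)^{m-1}g(w,R/u)$. Thus $|g|\lesssim M$ for $0\le w\le1$ and $|z-\phi(w)|\le s$, where $\phi(w)=R/u(\omega_0+\theta w)$.

Apply Lemma 10 with $D=m-1$, and use (7.1). All coefficients of the homogeneous polynomial $\tilde G(y_1,y_2,ay_1+by_2+\kappa z)$ are $O(M')$, where $M'=(\kappa/s)^{2\delta-1}M$. Hence $|\tilde G|\lesssim M'$ on the product
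$$\{|y|\le1,\ |ay_1+by_2|\le\kappa\}\times\{|z|\le\kappa\}.$$
In the original variables this product is $Z\times[-\kappa t_0,\kappa t_0]$, with $|Z|\gtrsim R^2\theta\kappa$. Lemma 9 gives
$$(R^2\theta t_0\kappa^2)^\delta\lesssim\kappa t_0M'=\frac{\kappa^{2\delta}s^{2-2\delta}}{\lambda\ell r}.$$
Since $s^2\ge\ell r$ and $\delta\ge1$, we conclude that $(R^2\ell\theta\cdot rt_0)^\delta\lesssim1/\lambda$. Together with (7.3), this proves (7.2), and hence Theorem 4. ∎

## 8. Limits of the theorems

### A logarithm is necessary in Theorem 2

Let $S=x_1^2(t-x_2)^4$ on $[0,1]^3$. For $x_1\ge C\lambda^{-1/2}$ and $\frac14\le x_2\le\frac34$, we have $|T_\lambda1(x)|\approx(\lambda x_1^2)^{-1/4}$. Hence $\|T_\lambda\|_{2\to2}^2\gtrsim\lambda^{-1/2}\log\lambda$.

For $J=[t_0,t_0+r]$, substitute $t=t_0+r\tau$, $u=\lambda^{1/2}r^2x_1$ and $v=(x_2-t_0)/r$. Then $\lambda S=u^2(\tau-v)^4$ and $r\,dx=\lambda^{-1/2}du\,dv$. On $E(\xi,J)$, each of $u^2$ and $u^2v^3$ stays in an interval of length $O(1)$. So the fibre over $v$ has measure $O(\min(1,|v|^{-3/2}))$, and $\mathcal K_{2,2}^2\lesssim\lambda^{-1/2}$. Therefore
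$$\|T_\lambda\|_{2\to2}\gtrsim(\log\lambda)^{1/2}\,\mathcal K_{2,2}(\lambda S).$$

### Theorem 1 fails in $2+2$ dimensions

Let $S=(x_2-y_2-x_1y_1)^2$ on $[0,1]^2\times[0,1]^2$. Test on fixed positive bumps near an interior zero of $S$. Stationary phase gives $\|T_\lambda\|_{2\to2}\gtrsim\lambda^{-1/2}$.

Suppose instead that all double differences of $\lambda S$ on $E\times E'$ are $O(1)$. Up to terms in $x$ alone or $y$ alone,
$$S=(x_2,\ x_1x_2,\ x_1,\ x_1^2)\cdot(-2y_2,\ -2y_1,\ 2y_1y_2,\ y_1^2).$$
Let $w=w(h)$ be the measure of the set of $x_1$ whose fibre in $E$ has measure at least $h$. Define $w'=w'(h')$ in the same way for $E'$, and suppose both are positive.

Choose three such fibres of $E$ at mutual distance $\gtrsim w$. In each of two of them choose two points at distance $\gtrsim h$, and choose one point in the third. The images of these five points under the first vector above span a simplex of volume $\gtrsim w^4h^2$. Do the same for $E'$.

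The determinant of the resulting $4\times4$ matrix of double differences gives $w^4h^2w'^4h'^2\lesssim\lambda^{-4}$. A double difference within one fibre of each set gives $hh'\lesssim\lambda^{-1}$. Thus $ww'\lesssim\min\big(1,\lambda^{-3/2}/(hh')\big)$.

Integrating in $h$ and $h'$ gives $(|E||E'|)^{1/2}\lesssim\lambda^{-3/4}\log\lambda$. So Knapp examples miss the norm by a power of $\lambda$.

### Theorem 4 fails in $3+1$ dimensions

Let $S=t(x_1^2+x_2^2-x_3^2)^3$ on $[-1,1]^4$. In any linear coordinates, the Newton polytope of a nondegenerate ternary quadratic form contains $(\frac23,\frac23,\frac23)$, because some term of its determinant is nonzero. Hence the modified Newton distance is $2$, which would predict decay $\lambda^{-1/4}$. But $|E(0,[-1,1])|\gtrsim\lambda^{-1/3}$, so $\|T_\lambda\|_{2\to2}\gtrsim\lambda^{-1/6}$.
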